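\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[linktocpage=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Riem}{Riem}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

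\title{From $S^1$ symmetry to toric symmetry for gravitational instantons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Riemannian counterpart of Hawking's rigidity theorem. There is a universal constant $W_0$ such that an isometric $S^1$-action on a complete, simply connected, Ricci-flat four-manifold extends to an isometric $T^2$-action, provided that it has fixed points, that these are isolated, and that their weights are at least $W_0$. Nothing is assumed about Betti numbers, asymptotics, special geometry, or the norm of the Killing field. For such actions, the classification of $S^1$-symmetric instantons of arbitrary topology therefore reduces to the toric case. One consequence is a uniqueness theorem, under $S^1$ symmetry, for the non-Hermitian four-nut instantons of Li and Sun.
\end{abstract}

\maketitle
\tableofcontents

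\section{Introduction}\label{sec:intro}

By a gravitational instanton we mean a complete, non-compact, Ricci-flat four-manifold whose curvature decays at least quadratically. The uniqueness theory of these spaces is modelled on that of stationary black holes, which has two steps. Hawking's rigidity theorem \cite{Haw} first produces a second Killing field. The field equations then reduce to a harmonic map problem in two variables. For instantons the second step is now well developed. This paper concerns the first: when is an instanton with $S^1$ symmetry \emph{toric}, in the sense that it has an effective isometric $T^2$-action?

Aksteiner, Andersson, Dahl, Nilsson and Simon \cite{AADNS} studied asymptotically locally flat (ALF) and asymptotically flat (AF) instantons with an $S^1$-action generated by a bounded Killing field. They proved that such a metric is Kerr if the manifold is $S^2\times\R^2$, Taub-bolt if it is $\CP^2\setminus\{\mathrm{pt.}\}$, and Hermitian if it is $\CP^2\setminus S^1$. By Li's classification of Hermitian instantons \cite{Li}, the last case gives the Chen--Teo family. In each case a divergence identity first shows that the metric is Hermitian, and the second Killing field is a consequence of this.

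It was conjectured in \cite{AADNS} that all ALF instantons are Hermitian. Li and Sun \cite{LS} disproved this by constructing toric AF instantons on manifolds $X_n$ with $b_2=n$, which for $n\geq3$ are Hermitian in neither orientation. Explicit non-Hermitian examples appear in \cite{Teo,ADN1,Jones}. Andersson, Dahl and Nilsson have since shown that simply connected toric instantons with finitely many fixed points, and at least one, are solitons given by a closed formula \cite{ADN1}, and they have classified those with four fixed points \cite{ADN2}. These results assume toric symmetry. On the new manifolds, the method of \cite{AADNS} cannot supply that assumption, since its conclusion is false there.

We shall produce the second Killing field directly. Recall that near an isolated fixed point, or \emph{nut}, an effective $S^1$-action has the form
\[
e^{is}\cdot(z_1,z_2)=(e^{iw_1s}z_1,e^{\pm iw_2s}z_2),
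\]
with coprime positive integers $w_1,w_2$ called the \emph{weights}.

\begin{definition}\label{def:weight}
An effective $S^1$-action on a four-manifold has \emph{weight at least $W$} if its fixed point set is non-empty and consists of nuts, and both weights of every nut are at least $W$.
\end{definition}

\begin{thm}\label{thm:main}
There is a constant $W_0$ with the following property. Let $(M,g)$ be a complete, simply connected, Ricci-flat four-manifold with an isometric $S^1$-action of weight at least $W_0$. Then the action extends to an effective isometric action of $T^2$.
\end{thm}

The constant is independent of $M$. The number of nuts may be infinite, the curvature need not decay, and the Killing field need not be bounded. Together with the toric theory, this gives the following uniqueness results.

\begin{cor}\label{cor:main}
Let $(M,g)$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
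\item\label{c:soliton} If the number of nuts is finite, then $(M,g)$ is a gravitational instanton with an ALF, AF or asymptotically locally Euclidean (ALE) end, and $g$ is one of the solitons of \cite{ADN1}.
\item\label{c:X3} If $M\cong X_3=(S^2\times\R^2)\#\CP^2\#\overline{\CP}{}^2$, then $g$ is one of the AF instantons of Li and Sun, which are determined up to scale by their twist at infinity.
\item\label{c:old} If $M\cong S^2\times\R^2$, $\CP^2\setminus\{\mathrm{pt.}\}$ or $\CP^2\setminus S^1$, then $g$ is Kerr, Taub-bolt or Chen--Teo, respectively.
\item\label{c:ALE} If $(M,g)$ is ALE, with group at infinity conjugate in $O(4)$ to a subgroup of $SU(2)$, then $g$ is a multi-Eguchi--Hanson metric with collinear centres.
\end{enumerate}
\end{cor}

To our knowledge, point \ref{c:X3} is the first uniqueness theorem for a non-Hermitian instanton that assumes only one Killing field. For the actions considered here, point \ref{c:old} removes the asymptotic assumptions of \cite{AADNS}, on both the metric and the Killing field.

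\begin{remark}\label{rem:hyp}
\begin{enumerate}
\item On a toric instanton, most circle subgroups satisfy the hypothesis. If the rod vectors are $v_0,\dots,v_n\in\Z^2$, then the subgroup generated by a primitive vector $\xi\in\Z^2$ has the weights $|\det(v_j,\xi)|$. Thus only the vectors in finitely many strips of bounded width are excluded. For the bounded Killing field of an AF instanton with twist $p/q$, the weights have the form $|a_jq+b_jp|$. In a compact interval of twists that avoids the numbers $-a_j/b_j$, all but finitely many rational twists are therefore covered.
\item The hypothesis cannot be dropped. A Gibbons--Hawking metric with non-collinear centres is not toric, and it has a circle action all of whose weights equal $1$.
\end{enumerate}
\end{remark}

The theorem falls short of a full classification of $S^1$-symmetric instantons. It does not treat bolts or small weights, and its proof gives no numerical value for $W_0$. We expect, but do not prove, the following.

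\begin{conj}\label{conj}
A simply connected AF instanton with a non-zero bounded Killing field is toric.
\end{conj}

Here is an outline of the argument. The non-free orbits form a curve $\cC$ in the three-manifold $N=M/S^1$, and the cone angle along $\cC$ is at most $2\pi/W$. Let $d$ be the distance to $\cC$, and let $\phi$ generate the deck group of the infinite cyclic cover of $N\setminus\cC$. Close to $\cC$, the isometry $\phi$ is a rotation through a small angle. We show that $\phi$ moves \emph{every} point by a small fraction of $d$, and then that it is the time-one map of a Killing field.

The first of these steps rests on the fact that cyclic covers of $N$ branched along $\cC$, of degree less than $W$, still satisfy volume comparison. This is used in Section \ref{sec:orbit} to find short linking loops at all scales. Two-fold branched covers of such orbit spaces were used by Grove and Wilking \cite{GW} in non-negative sectional curvature. In Section \ref{sec:killing} we bound the curvature by applying the $\epsilon$-regularity theorem of Cheeger and Tian \cite{CT} to finite quotients. Sections \ref{sec:limits} and \ref{sec:cover} combine these facts with Fukaya's description of collapse \cite{Fuk}, and with the maximum principle for the Ernst potentials, to control $\phi$.

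The second step is in Section \ref{sec:exact}. In general, collapse gives symmetry only for a nearby metric \cite{CFG}; see \cite{Lott} for the almost Ricci-flat case. Similarly, an analytic map close to the identity embeds in a flow only up to an exponentially small error \cite{Nei}. We remove the error by an iteration in which the linearized Einstein equations restore the derivative lost at each stage. This is related in spirit to Rong's use of the Ricci flow to improve the invariance of collapsed metrics \cite{Rong}.

\section{The orbit space}\label{sec:orbit}

Throughout, $(M,g)$ is complete, simply connected and Ricci-flat, and the Killing field $\xi$ generates an $S^1$-action of weight at least $W$, where $W\geq10^4$ is an integer. The letters $c,C,C_k$ denote positive constants independent of $M$, $g$ and $W$.

Let $N=M/S^1$, with the quotient metric. Let $\cC\subset N$ be the set of non-free orbits, and put
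\[
N^\circ=N\setminus\cC,\qquad d=\dist(\cdot,\cC).
\]
We write $M^\circ$ for the preimage of $N^\circ$, and regard functions on $N$ also as functions on $M$.

\subsection{Topology}
The following facts are standard; see \cite{Fin} and \cite[II.6.3]{Bre}. The space $N$ is a simply connected topological three-manifold. Near an orbit with isotropy $\Z_w$, it is the quotient of a smooth Riemannian three-ball by a rotation of order $w$. Near a nut it is topologically a cone over $S^3/S^1\cong S^2$, and exactly two arcs of $\cC$ meet there, with isotropy $\Z_{w_1}$ and $\Z_{w_2}$. Thus $\cC$ is a properly embedded, locally flat one-manifold without boundary. We orient its components.

\begin{lemma}\label{lem:top}
\begin{enumerate}
\item $N$ has exactly one end.
\item\label{t:class} Given an integer for each component of $\cC$, there is a unique class in $H^1(N^\circ;\Z)$ taking these values on the meridians.
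\item\label{t:order} Every non-trivial finite isotropy group has order at least $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $M$ were compact, $\xi$ would be parallel and could not vanish. If $M$ had more than one end, it would split off a line. It would then be flat, and hence equal to $\R^4$, which has one end. Since $M\to N$ is proper with connected fibres, the first point follows.

Consequently $H_2(N)\cong H^1_c(N)=0$, and so $H^1(N)=H^2(N)=0$. The exact sequence of the pair and the Thom isomorphism give $H^1(N^\circ)\cong H^2(N,N^\circ)\cong H^0(\cC)$. This is the second point.

For the third, it suffices to show that every component $K$ of $\cC$ contains a nut. Otherwise the isotropy along $K$ is a fixed group $\Z_w$, $w\geq2$, and the preimage $K'\subset M$ is a surface. The linking number with $K$, modulo $w$, defines a homomorphism $\pi_1(M\setminus K')\to\Z_w$. It is onto because the orbits are connected. A meridian of $K'$ projects to $w$ times a meridian of $K$, so this homomorphism factors through $\pi_1(M)=1$, a contradiction.
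\end{proof}

The \emph{linking number} of a loop in $N^\circ$ is its pairing with the class that equals $1$ on all meridians. We denote the associated infinite cyclic cover by $\tilde N\to N^\circ$, and the generator of its deck group by $\phi$.

\subsection{Branched covers}
Let $\alpha\in H^1(N^\circ;\Z)$ take the value $1$ on some meridian, and let $1\leq k<W$. Let $\hat N^\circ\to N^\circ$ be the $k$-fold cyclic cover defined by $\alpha$, and let $\hat N$ be its metric completion. This is a branched cover of $N$ and a proper length space. Denote by $\fm$ the lift to $\hat N$ of the push-forward of the volume measure of $M$.

\begin{lemma}[Volume comparison]\label{lem:BG}
Shortest paths between points of $\hat N^\circ$ stay in $\hat N^\circ$. For $x\in\hat N^\circ$, the function $r^{-4}\fm(B(x,r))$ is non-increasing.
\end{lemma}

\begin{proof}
Suppose that such a path first leaves $\hat N^\circ$ at a point $p$. By the slice theorem, the rescalings of $\hat N$ at $p$ converge to a metric cone over a surface of revolution $\Sigma$. The path converges to a line through the vertex, so its incoming direction has distance $\pi$ from some point of $\Sigma$.

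If $p$ lies over a nut, the meridians of $\Sigma$ have length $\pi/2$. Then $\Sigma$ has diameter $\pi/2$, which is impossible. Otherwise $\Sigma$ is the spherical suspension of a circle of length at most $2\pi k/W<2\pi$, by point \ref{t:order} of Lemma \ref{lem:top}. The only points at distance $\pi$ are then the poles, so the path arrives tangentially to $\cC$. But up to $p$ it corresponds to a horizontal geodesic of $M$, and the fixed set of the isotropy group is totally geodesic. The geodesic would therefore lie in this fixed set, contrary to its starting at a free orbit.

Now pull the circle bundle $M^\circ\to N^\circ$ back to $\hat N^\circ$. In the resulting Ricci-flat four-manifold, every point is joined to the orbit over $x$ by a minimizing horizontal geodesic. Along these geodesics, the Riccati inequality gives $\Delta r\leq3/r$ for the distance $r$ from the orbit. Hence the volume element in normal polar coordinates, divided by $r^3$, is non-increasing up to the cut locus. Integration gives the result, as in the Bishop--Gromov theorem.
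\end{proof}

\begin{prop}\label{prop:loops}
Let $\eta=6(W-1)^{-1/4}$.
\begin{enumerate}
\item\label{l:unbounded} Every component of $\cC$ is unbounded.
\item\label{l:short} At every $x\in N^\circ$ there is a loop in $N^\circ$ of length at most $\eta\,d(x)$ with non-zero linking number.
\end{enumerate}
\end{prop}

\begin{proof}
Take $k=W-1$. Suppose that $K$ is a compact component, and let $\alpha$ be the linking number with $K$ alone. This is the intersection number with a compact $2$-chain $A$ bounded by $K$. Fix $x\in N^\circ$ and a lift $\hat x$, and take $y\in N^\circ$ at a large distance $R$ from $x$. The $k$ lifts $y_j$ of $y$ lie in $B(\hat x,2R)$. A path between two of them projects to a loop that meets $A$, so their mutual distances are at least $R$. The balls $B(y_j,R/2)$ are thus disjoint subsets of $B(\hat x,5R/2)$, which in turn lies in each $B(y_j,9R/2)$. Lemma \ref{lem:BG} gives $k\leq9^4$, a contradiction.

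For the second point, let $\alpha$ equal $1$ on all meridians. There is only one point of $\hat N$ over a point of $\cC$ nearest to $x$. Hence the $k$ lifts of $x$ have mutual distances at most $2d(x)$. Let $\epsilon\,d(x)$ be the least of these distances. The balls of radius $\epsilon\,d(x)/2$ about the lifts are disjoint, have equal measure, and lie in $B(\hat x,3d(x))$. Therefore $k\leq(6/\epsilon)^4$, that is, $\epsilon\leq\eta$. A shortest path between two nearest lifts projects to the required loop.
\end{proof}

\section{Field equations and curvature}\label{sec:killing}

We recall the reduction of the field equations; see \cite[\S4 and Appendix C]{AADNS}. Let $\lambda=|\xi|^2$. Since $M$ is simply connected, there is a global twist potential $\omega$, with $\nabla_a\omega=\epsilon_{abcd}\xi^b\nabla^c\xi^d$. The Ernst potentials $\cE^\pm=\lambda\pm\omega$ are invariant under the action and satisfy
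\begin{equation}\label{eq:ernst}
\lambda\Delta\cE^\pm=|\nabla\cE^\pm|^2=\lambda|\cF^\pm|^2,
\end{equation}
where $\cF^\pm$ are twice the self dual and anti-self dual parts of $\nabla\xi$.

On $M^\circ$ write $g=\lambda\vartheta^2+\lambda^{-1}\gamma$, where $\vartheta$ is the connection form and $\gamma$ is a metric on $N^\circ$. For a suitable orientation,
\begin{equation}\label{eq:conn}
\mathrm d\vartheta=\lambda^{-2}*_\gamma\mathrm d\omega ,
\end{equation}
and the triple $\bg=(\gamma,\lambda,\omega)$ satisfies
\begin{equation}\label{eq:reduced}
\Ric_\gamma=\frac{\mathrm d\lambda\otimes\mathrm d\lambda-\mathrm d\omega\otimes\mathrm d\omega}{2\lambda^2},\qquad
\lambda\Delta_\gamma\cE^\pm=|\mathrm d\cE^\pm|_\gamma^2 .
\end{equation}

We use the following case of \cite[Theorem 0.8]{CT}, which requires no lower volume bound. There are $\epsilon_0,C>0$ such that if a unit ball in a Ricci-flat four-manifold has compact closure and $\int|\Riem|^2\leq\epsilon_0$ over it, then $|\Riem|\leq C$ on the concentric ball of radius $1/2$.

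\begin{lemma}\label{lem:curv}
Let $F\subset M$ be the fixed point set. For all $k\geq0$,
\[
|\nabla^k\Riem|\leq C_k\dist(\cdot,F)^{-2-k}\leq C_k\,d^{-2-k}.
\]
\end{lemma}

\begin{proof}
Scale so that $\dist(x,F)=3$, and let $U$ be the set of points at distance less than $2$ from the orbit of $x$. Its closure is compact and misses $F$, so only finitely many isotropy groups occur there, all of them finite. For each large prime $n$, the group $\Z_n\subset S^1$ thus acts freely on $U$. In $U/\Z_n$, the unit ball about the image of $x$ has compact closure, and
\[
\int_{U/\Z_n}|\Riem|^2=\frac1n\int_U|\Riem|^2\leq\epsilon_0
\]
if $n$ is large enough. This bounds the curvature on $B(x,1/2)$. The derivative bounds follow from elliptic regularity for the metric pulled back by $\exp_x$.
\end{proof}

\section{Rescaled limits}\label{sec:limits}

A \emph{normalized sequence} consists of spaces $(M_i,g_i,\xi_i)$ as above with $W_i\to\infty$, and points $x_i\in N_i^\circ$, scaled so that $d(x_i)=1$. We pass to subsequences without further mention. By Gromov compactness, $(N_i,x_i)$ converges to a proper length space $(X,x)$. The functions $d$ converge to a function $d$ on $X$, whose zero set is the limit of $\cC_i$. Let $X^\circ$ be the component of $\{d>0\}$ containing $x$.

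\subsection{Charts}
Let $y\in X^\circ$, and choose points of $M_i$ whose orbits converge to $y$. Pull $g_i$ back by the exponential map at these points to a ball $B\subset\R^4$ of radius $c\,d(y)$. By Lemma \ref{lem:curv}, the resulting metrics converge smoothly to a Ricci-flat metric. We call $B$ a \emph{chart} at $y$. Multiply $\xi_i$ by a constant so that $|\xi_i|+|\nabla\xi_i|=1$ at $0\in B$. Then $\xi_i$ converges smoothly to a non-zero Killing field $\xi_\infty$ on $B$.

Let $G_i$ be the local group of isometries, from a smaller concentric ball into $B$, that cover elements of $S^1$. For $a\in G_i$, a path from $z$ to $az$ projects to a loop in $N_i^\circ$ whose linking number depends only on $a$. Let $G_i'$ consist of the elements with linking number zero.

We use the following facts from \cite[\S3]{Fuk}. The local groups $G_i'\subset G_i$ converge to closed local Lie groups of isometries $G'\subset G$, with nilpotent Lie algebras. Moreover, a neighbourhood of $y$ in $X$ is isometric to a neighbourhood of the image of $0$ in $B/G$. To be exactly in the setting of \cite{Fuk}, divide $M_i^\circ$ and its infinite cyclic cover by $\Z_{n_i}\subset S^1$, with $n_i\to\infty$ so fast that the limits are unchanged. Note that $G'$ contains the flow of $\xi_\infty$.

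Two elementary facts will be used repeatedly.
\begin{itemize}
\item[(A)] If the forward orbit of a point under an isometry, or under a Killing flow, stays in a small convex ball, then the circumcentre of its closure is a fixed point.
\item[(B)] Two Killing fields that are linearly independent over $\R$ are pointwise independent on a dense open set.
\end{itemize}

\begin{lemma}\label{lem:rank}
For every $z\in B$ near $0$, we have $\dim Gz>\dim G'z$.
\end{lemma}

\begin{proof}
Let $\tilde z_i\in\tilde N_i$ correspond to $z$. By point \ref{l:short} of Proposition \ref{prop:loops}, a non-trivial deck transformation moves $\tilde z_i$ by $o(1)$. Its powers take $\tilde z_i$ out of every compact set, in steps of equal length. For each small $s>0$, there is therefore a point of the deck orbit at distance $s+o(1)$ from $\tilde z_i$. Near $\tilde z_i$, distances in $\tilde N_i$ are distances between $G_i'$-orbits in $B$. In the limit we obtain a point of $Gz$ at distance $s$ from both $z$ and $G'z$. Thus the submanifolds $G'z\subset Gz$ do not agree in any neighbourhood of $z$.
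\end{proof}

\subsection{One-dimensional limits}
We call a normalized sequence \emph{thin} if, in a chart at $x$, some orbit of $G$ has codimension at most one. Codimension zero cannot occur, since $X$ is connected and is not a point. The dimension of the local quotients $B/G$ is locally constant. Hence in the thin case $X^\circ$ is a connected one-manifold, possibly with boundary.

\begin{prop}\label{prop:thin}
For a thin sequence, the following holds.
\begin{enumerate}
\item\label{p:interval} There is an arclength coordinate $t$ identifying $X^\circ$ with $(-\infty,1)$ or $[t_0,1)$, such that $t(x)=0$ and $d=1-t$.
\item\label{p:sep} Let $y$ be an interior point of $X^\circ$. There are closed balls $D_i\subset N_i^\circ$ shrinking to $y$, and bounded components $V_i$ of $N_i\setminus D_i$ disjoint from $\cC_i$, with the following property. Every sequence converging to a point of $\{t<t(y)\}$ eventually lies in $V_i$.
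\item\label{p:flat} In every chart, $\xi_\infty$ is parallel and the limit metric is flat.
\item\label{p:sub} In every chart, $\Delta t\geq0$ in the sense of distributions.
\end{enumerate}
\end{prop}

\begin{proof}
A shortest path from $x$ to $\{d=0\}$ leaves every compact subset of $X^\circ$. Thus $X^\circ$ is an interval, and we choose $t$ to increase from $0$ to $1$ along this path.

Let $y$ be an interior point, and let $y^\pm$ have coordinates $t(y)\pm s$, with $s$ small. Choose $y_i\to y$ and $y_i^\pm\to y^\pm$. Let $D_i$ be the closed ball about $y_i$ of radius $s_i$, where $s_i\to0$ is much larger than the error of the Gromov--Hausdorff approximation. Then $B(y_i,3s)\setminus D_i$ is the disjoint union of two open sets $A_i^\pm\ni y_i^\pm$, according to the side of $y$ to which a point is mapped. Define a continuous map $u\colon N_i\to\R/\Z$ by
\[
u=\tfrac12\ \text{ on }D_i,\qquad
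u=\tfrac12\pm\tfrac12\min\{1,\dist(\cdot,D_i)/s_i\}\ \text{ on }A_i^\pm,
\]
and $u=0$ elsewhere. Along a path from $y_i^-$ to $y_i^+$ in $B(y_i,3s)$, the increment of $u$ is $1$. Along a path between these points that avoids $D_i=u^{-1}(1/2)$, the increment would be $0$. Since $N_i$ is simply connected, $y_i^-$ and $y_i^+$ lie in different components of $N_i\setminus D_i$.

By Lemma \ref{lem:top}, exactly one component is unbounded. By point \ref{l:unbounded} of Proposition \ref{prop:loops}, it contains $\cC_i$. Now a curve in $X$ avoiding $y$ is approximated by curves in $N_i$ avoiding $D_i$. Since $y^+$ is joined to $\{d=0\}$ by such a curve, $y_i^+$ lies in the unbounded component. The component $V_i$ of $y_i^-$ therefore has the properties in point \ref{p:sep}.

If the lower end of $X^\circ$ were open and at finite distance, it would converge to a point of $\{d=0\}$, and $V_i$ would meet $\cC_i$. So this does not happen. Every path from $X^\circ$ to $\{d=0\}$ thus leaves through the upper end, which gives point \ref{p:interval}.

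Next, $\lambda>0$ over the compact set $\overline V_i$. We may read \eqref{eq:ernst} as a linear equation for $\cE^\pm$ without zeroth order term. By the maximum principle, the oscillation of $\cE^\pm$ on $V_i$ is at most its oscillation on $D_i$. With the normalization of $\xi_i$ used in a chart at $y$, the gradients of $\cE^\pm$ are bounded near $y_i$, so this oscillation tends to zero. The Ernst potentials of $\xi_\infty$ are therefore constant on an open subset of the chart. By \eqref{eq:ernst}, $\xi_\infty$ is parallel there, and by analyticity it is parallel on the whole chart. A chart at an endpoint overlaps charts at interior points, so the same holds for it. A Ricci-flat four-manifold with a non-zero parallel vector field is flat. This proves point \ref{p:flat}.

Finally, given a chart, choose $y$ so that $t<t(y)$ on its closure. Let $r_i$ be the distance from an orbit in the unbounded component of $N_i\setminus D_i$, chosen so that $r_i(y_i)\to\infty$. Every path from $V_i$ to this orbit meets $D_i$. Hence $r_i-r_i(y_i)\to t(y)-t$ uniformly on the chart. The distributional inequality $\Delta r_i\leq3/r_i$ passes to the limit and gives point \ref{p:sub}.
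\end{proof}

\begin{cor}\label{cor:grad}
There is a constant $C$ such that, for $W$ sufficiently large, $d\,|\nabla\xi|\leq C|\xi|$ on $M^\circ$.
\end{cor}

\begin{proof}
Otherwise there is a normalized sequence with $\xi_\infty(0)=0$ in a chart at $x$. The fields $\xi_i$ have no zeros in the chart. By (A), their trajectories through $0$ leave a ball of fixed size. Hence $\dim G'0\geq1$, and the Lie algebra of $G'$ contains a field independent of $\xi_\infty$. By (B), $G'$ has orbits of dimension at least two. By Lemma \ref{lem:rank}, the sequence is thin. But then $\xi_\infty$ is parallel and vanishes at $0$, so it is zero, a contradiction.
\end{proof}

\subsection{Charts on the orbit space}\label{sec:3charts}
From now on $W$ is large enough for Corollary \ref{cor:grad} to apply. The identity $\nabla^2\xi=\Riem*\xi$ then gives
\begin{equation}\label{eq:xibounds}
|\nabla^k\xi|\leq C_k\,d^{-k}|\xi| .
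\end{equation}
By O'Neill's formula, the $k$th derivative of the curvature of $N^\circ$ is bounded by $C_kd^{-2-k}$.

We may therefore use three-dimensional charts, defined by the exponential map of $N_i^\circ$. Let $H_i$ be the discrete local group of covering transformations of such a chart, and let $H_i'$ consist of the elements with linking number zero. Let $H'\subset H$ be the limits, and let $\fh$ be the nilpotent Lie algebra of $H$. The space $X$ is again locally the quotient of the chart by $H$. In particular, the sequence is thin if $H$ has a two-dimensional orbit. Lemma \ref{lem:rank} holds for $H'\subset H$, with the same proof.

Suppose that $a_i\in H_i$ are non-trivial and converge to the identity. An isometry is determined by its $1$-jet through the Jacobi equation. It follows that there are numbers $\epsilon_i\to0$ and a Killing field $\zeta\neq0$ with
\begin{equation}\label{eq:small}
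a_i=\id+\epsilon_i(\zeta+o(1))\quad\text{in }C^1 .
\end{equation}
The powers of $a_i$ converge to the flow of $\zeta$, so $\zeta\in\fh$.

\begin{lemma}\label{lem:model}
For a thin sequence, a three-dimensional chart at $x$ is Euclidean. Near $0$, one of the following holds.
\begin{enumerate}
\item $\fh$ consists of the translations of a plane through $0$. Moreover $t=s$ or $t=|s|$, where $s$ is a signed distance from the plane.
\item $\fh$ is spanned by the translation along a line and the rotation about it. Moreover $t-R$ is constant, where $R$ is the distance from the line.
\end{enumerate}
In particular, if $0\neq\zeta\in\fh$, then $|\nabla\zeta|$ is constant, and $|\zeta|$ is a non-decreasing function of $t$ which is positive over interior points of $X^\circ$.
\end{lemma}

\begin{proof}
The chart is flat by point \ref{p:flat} of Proposition \ref{prop:thin}, and the principal orbits are surfaces. If $\fh$ consists of translations, we are in the first case. Otherwise $\fh$ contains a field $\zeta$ with non-zero rotational part. Being nilpotent, $\fh$ lies in the generalized kernel of $\operatorname{ad}\zeta$. This kernel is spanned by the translation along the axis of $\zeta$ and the rotation about it, so it equals $\fh$. Then $t\mp R$ is constant, and point \ref{p:sub} of Proposition \ref{prop:thin} fixes the sign. In the second case, every field in $\fh$ has squared norm of the form $a^2+b^2R^2$.
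\end{proof}

\section{The infinite cyclic cover}\label{sec:cover}

We first show that $\tilde N$ is not collapsed at the scale $d$, and then that $\phi$ is close to the identity at this scale.

\begin{lemma}\label{lem:inj}
There is a constant $\iota>0$ such that, for $W$ sufficiently large, the injectivity radius of $\tilde N$ is everywhere at least $\iota d$.
\end{lemma}

\begin{proof}
Otherwise, in view of the curvature bound, there is a normalized sequence with non-trivial geodesic loops at $x_i$ of linking number zero and lengths $b_i\to0$. The corresponding elements $a_i\in H_i'$ have no fixed points. By (A), their powers take $0$ out of a ball of fixed size. Hence $\dim H'0\geq1$. By Lemma \ref{lem:rank}, the sequence is thin and $\dim H0=2$.

Let $V_i$ be given by Proposition \ref{prop:thin}, for the point with $t=1/2$. Consider the points $z\in\overline V_i$ at which there is a non-trivial geodesic loop of linking number zero and length at most $b_id(z)$. They form a compact set containing $x_i$. Replace $x_i$ by a point of this set at which $d$ is maximal. Since $d\to1/2$ on $\partial V_i$, the ball $B(x_i,d(x_i)/3)$ lies in $V_i$. Rescale to obtain a new normalized sequence, and let $a_i$ now correspond to the short loop at the new base point. By the first paragraph, this sequence is also thin, with $\dim H0=2$.

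Suppose that $x$ is an interior point of $X^\circ$. Let $z$ be a point at a small fixed distance from $0$ on the normal line to $H0$, on the side where $t<0$. We claim that
\begin{equation}\label{eq:inward}
\dist(z,a_iz)\leq(1+o(1))\dist(0,a_i0).
\end{equation}
The limit $a$ of $a_i$ fixes $0$ and preserves $t$ and the orientation. It is therefore a rotation about the normal line.

If $a$ is the identity, write $a_i$ as in \eqref{eq:small}. By Lemma \ref{lem:model}, $0<|\zeta(z)|\leq|\zeta(0)|$, which gives \eqref{eq:inward}.

We show that $a$ cannot be a non-trivial rotation. Near $x$ the limit is a smooth interval, and the curvature of $N_i^\circ$ is bounded. By the fibration theorem \cite{Fuk0,CFG}, a neighbourhood of $x_i$ fibres over this interval by an almost Riemannian submersion. Its lift $f_i$ to the chart is $a_i$-invariant and converges to $t$ in $C^1$. The surfaces $\{f_i=f_i(0)\}$ are thus $a_i$-invariant and converge in $C^1$ to $H0$. On $H0$, a non-trivial rotation has a non-degenerate fixed point at $0$. This fixed point would persist for $a_i$, which is impossible. So \eqref{eq:inward} holds.

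Since $d(z)=1-t(z)>1$, the image of $z$ in $V_i$ belongs to the compact set considered above and has a larger value of $d$. This contradicts the choice of $x_i$.

It remains to consider the case where $x$ is an endpoint. Since $\dim H0=2$, Lemma \ref{lem:model} gives $t=|s|$ on some ball $B(0,10r)$, and an element of $H$ fixes $0$ and reverses $s$. For large $i$, each $h\in H_i$ moving $0$ by at most $4r$ has a sign $\sigma(h)=\pm1$ such that $h^*\mathrm ds$ is close to $\sigma(h)\,\mathrm ds$. This sign is multiplicative. The identifications $(z,e)\sim(hz,\sigma(h)e)$ on $B(0,r)\times\{\pm1\}$ define a double cover of $B(x_i,r)$. It is non-trivial, since some element of sign $-1$ moves $0$ by $o(1)$. Over the complement of $B(x_i,r/2)$ it has the section $(z,\operatorname{sgn}s(z))$. It therefore extends to a non-trivial double cover of $N_i$, contrary to simple connectivity.
\end{proof}

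Let $a$ be a deck transformation moving $z\in\tilde N$ by less than $\iota d(z)$. Its differential at $z$, followed by parallel transport back along the short geodesic, is a rotation through some angle $\theta\in[0,\pi]$. Put
\[
\|a\|_z=\frac{\dist(z,az)}{d(z)}+\theta ,
\]
and put $\|a\|_z=\infty$ for all other deck transformations. As the deck group is abelian, $\|a\|_z$ is a function on $N^\circ$. It is continuous wherever it is less than $\iota$. In the situation of \eqref{eq:small}, using the operator norm for $\nabla\zeta$,
\begin{equation}\label{eq:norm}
\|a_i\|_z=\epsilon_i\Big(\frac{|\zeta(z)|}{d(z)}+|\nabla\zeta(z)|+o(1)\Big).
\end{equation}

\begin{prop}\label{prop:small}
For $W$ sufficiently large, $\|\phi\|_z<\eta^{1/8}$ for all $z\in N^\circ$.
\end{prop}

\begin{proof}
Along a geodesic that ends orthogonally on an arc of $\cC$ with isotropy $\Z_w$, the function $\|\phi\|$ tends to $2\sin(\pi/w)+2\pi/w\leq4\pi/W$. Hence some component $U$ of $\{\|\phi\|<\eta^{1/8}\}$ has a point of $\cC$ in its closure. Suppose the proposition fails. Since $N^\circ$ is connected, there is then a normalized sequence with
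\[
x_i\in\partial U_i,\qquad\|\phi_i\|_{x_i}=\eta_i^{1/8}.
\]
By Lemma \ref{lem:inj}, we may take the chart at $x$ to be embedded in $\tilde N_i$, so that $H_i$ consists of deck transformations. Until the last paragraph of the proof, norms are evaluated at $x_i$.

Let $a_i$ be a non-trivial deck transformation of least norm. We claim that
\begin{equation}\label{eq:least}
\|a_i\|\leq C\eta_i^{1/4}.
\end{equation}
Indeed, by Proposition \ref{prop:loops} some non-trivial element moves the base point by at most $\eta_i$. Its first $\lfloor\eta_i^{-3/4}\rfloor$ powers move it by at most $\eta_i^{1/4}$. Since $\dim SO(3)=3$, two of these powers have rotational parts within $C\eta_i^{1/4}$ of each other. Their quotient is non-trivial and satisfies the stated bound.

Next we show that $\dim\fh\geq2$. By \eqref{eq:least}, $a_i\neq\phi_i^{\pm1}$ for large $i$. As $\phi_i$ generates an infinite cyclic group, it is not a power of $a_i$. Let $b_i$ have least norm in the coset $\phi_i\langle a_i\rangle$. Then $b_i$ is non-trivial, and
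\[
\|a_i\|\leq\|b_i\|\leq\|\phi_i\|\to0 .
\]
Suppose that $\dim\fh=1$. After replacing $a_i$ by its inverse if necessary, \eqref{eq:small} gives
\[
a_i=\id+\|a_i\|(\zeta+o(1)),\qquad b_i=\id+\|b_i\|(\zeta+o(1)),
\]
with the same field $\zeta$. Let $n_i$ be an integer nearest to $\|b_i\|/\|a_i\|$. Then
\[
\|b_ia_i^{-n_i}\|\leq\tfrac12\|a_i\|+o(\|b_i\|)<\|b_i\|,
\]
contrary to the choice of $b_i$. Thus $\dim\fh\geq2$, and by (B) the sequence is thin.

Finally, write $\phi_i$ as in \eqref{eq:small}, with limit field $\zeta$. Fix $y\in X^\circ$ with $t(y)>0$ small. By Lemma \ref{lem:model} and the identity $d=1-t$, the quantity $|\zeta|/d+|\nabla\zeta|$ is strictly larger over $y$ than over $x$. By \eqref{eq:norm}, we get $\|\phi_i\|>\eta_i^{1/8}$ on the balls $D_i$ of Proposition \ref{prop:thin}, for large $i$. The connected set $U_i$ therefore misses $D_i$. It meets $V_i$, because $x_i\in V_i$, and so it is contained in $V_i$. This is impossible, since $\overline U_i$ meets $\cC_i$.
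\end{proof}

\section{Construction of a Killing field}\label{sec:exact}

The deck transformation $\phi$ preserves the lift to $\tilde N$ of the triple $\bg=(\gamma,\lambda,\omega)$. This section proves the following.

\begin{prop}\label{prop:exact}
For $W$ sufficiently large, $\phi$ is the time-one map of a vector field $Y$ on $\tilde N$ with $\Lie_Y\bg=0$.
\end{prop}

\subsection{Norms}
Fix a small constant $0<c<\iota$. For $z\in\tilde N$, identify $B(z,c\,d(z))$ with the unit ball by rescaled normal coordinates. In this chart, multiply $g$ and $\xi$ by constants so that the radius is $1$ and $\lambda(z)=1$, and subtract a constant from $\omega$ so that $\omega(z)=0$. By Lemma \ref{lem:curv}, \eqref{eq:xibounds} and Lemma \ref{lem:inj}, $\gamma$ is then close to the Euclidean metric, $\lambda$ is close to $1$, and all derivatives of $\bg$ are uniformly bounded. Transition maps and ratios of normalizing constants of overlapping charts are also uniformly bounded. We take $c$ so small that the Dirichlet problem for the operator
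\[
P=\Delta_\gamma+\Ric_\gamma
\]
on vector fields is uniformly coercive in each chart.

For a tensor field, or for the difference of two maps close to the identity, let $\|\cdot\|_k$ be the supremum over all charts of the $C^k$ norm on the ball of radius $1/2$. Every point of $\tilde N$ is the centre of a chart, so using another radius gives an equivalent norm. Interior estimates therefore hold in these norms with no loss of domain.

For a smooth vector field $Y$, put $h=\Lie_Y\gamma$. We shall use the identities
\begin{gather}
PY=\Div h-\tfrac12\nabla\tr h,\label{eq:gauge}\\
2\nabla_a\nabla_bY_c=\nabla_ah_{bc}+\nabla_bh_{ac}-\nabla_ch_{ab}+(\Riem_\gamma*Y)_{abc}.\notag
\end{gather}
The second one, together with interpolation, gives
\begin{equation}\label{eq:korn}
\|Y\|_2\leq C(\|Y\|_0+\|\Lie_Y\bg\|_1).
\end{equation}
If $\|Y\|_0$ is small, the flow $\psi_t$ of $Y$ exists for $|t|\leq1$, and we define the error
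\[
E(Y)=\|\psi_1-\phi\|_0+\|\Lie_Y\bg\|_1 .
\]

\subsection{The iteration}

\begin{lemma}\label{lem:step}
There are constants $\tau_0,C_*>0$ with the following property. If $Y$ is smooth and $\|Y\|_0+E(Y)\leq\tau\leq\tau_0$, then there is a smooth vector field $Y'$ with
\[
\|Y'-Y\|_0\leq C_*E(Y),\qquad E(Y')\leq C_*\tau E(Y).
\]
\end{lemma}

\begin{proof}
Write $E=E(Y)$. We first replace $Y$ by a field whose error is of size $E$ in every $C^k$ norm.

Choose charts $B_\alpha$ with bounded overlap whose concentric balls of radius $1/4$ cover $\tilde N$. Choose a partition of unity $\chi_\alpha$, supported in the balls of radius $1/2$, with uniformly bounded derivatives. Solve
\[
PY_\alpha=0\ \text{ in }B_\alpha,\qquad Y_\alpha=Y\ \text{ on }\partial B_\alpha .
\]
By \eqref{eq:gauge}, $|PY|\leq CE$. The $W^{2,p}$ estimate then gives $|Y_\alpha-Y|_{C^1}\leq CE$, and so $|\Lie_{Y_\alpha}\bg|\leq CE$.

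By diffeomorphism invariance, $\Lie_{Y_\alpha}\bg$ solves the linearization of \eqref{eq:reduced}. By \eqref{eq:gauge}, its metric component satisfies $\Div h-\frac12\nabla\tr h=0$. In this gauge the linearized Ricci tensor is $-\frac12\Delta h$ plus terms of order zero. Hence $\Lie_{Y_\alpha}\bg$ solves a homogeneous linear system with the Laplacian as principal part and with uniformly bounded coefficients. By interior estimates, it is $O(E)$ in each $C^k$ norm on the ball of radius $3/4$.

Likewise, $Y_\alpha$ and $Y_\alpha-Y_\beta$ lie in the kernel of $P$. They are therefore $O(\tau)$ and $O(E)$, respectively, in each $C^k$ norm on these balls and their overlaps. Put $\bar Y=\sum\chi_\alpha Y_\alpha$. Writing $\bar Y=Y_\beta+\sum\chi_\alpha(Y_\alpha-Y_\beta)$ near the centre of $B_\beta$, we obtain
\begin{equation}\label{eq:smoothed}
\|\bar Y-Y\|_0\leq CE,\qquad\|\bar Y\|_k\leq C_k\tau,\qquad\|\Lie_{\bar Y}\bg\|_k\leq C_kE .
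\end{equation}

We now correct the time-one map. Let $\bar\psi_t$ be the flow of $\bar Y$, and put $\sigma=\phi^{-1}\circ\bar\psi_1$. Gronwall's inequality gives $\|\sigma-\id\|_0\leq CE$. Since $\phi^*\bg=\bg$, \eqref{eq:smoothed} gives
\begin{equation}\label{eq:average}
\sigma^*\bg-\bg=\int_0^1\bar\psi_t^*(\Lie_{\bar Y}\bg)\,\mathrm dt=\Lie_{\bar Y}\bg+O(\tau E)
\end{equation}
in each norm $\|\cdot\|_k$. In particular, $\|\sigma^*\gamma-\gamma\|_k\leq C_kE$, and the first derivatives of $\sigma$ are bounded. The transformation law for Christoffel symbols reads
\[
\partial_a\partial_b\sigma^c=\Gamma[\sigma^*\gamma]_{ab}^e\,\partial_e\sigma^c-(\Gamma[\gamma]^c_{ef}\circ\sigma)\,\partial_a\sigma^e\partial_b\sigma^f .
\]
Thus $u=\sigma-\id$ satisfies $|\partial^2u|\leq C(E+|u|+|\partial u|)$. Interpolation gives $\|u\|_2\leq CE$, and differentiating the equation gives $\|u\|_3\leq CE$.

Define the vector field $Z$ by $\sigma(z)=\exp^\gamma_zZ(z)$. Then $\|Z\|_3\leq CE$, and by Taylor's formula,
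\begin{equation}\label{eq:taylor}
\|\sigma-\id-Z\|_0+\|\sigma^*\bg-\bg-\Lie_Z\bg\|_1\leq CE^2\leq C\tau E .
\end{equation}
Set $Y'=\bar Y-Z$. Then $\|Y'-Y\|_0\leq CE$, and \eqref{eq:average} and \eqref{eq:taylor} give $\|\Lie_{Y'}\bg\|_1\leq C\tau E$.

It remains to compare the flow $\psi'_t$ of $Y'$ with $\phi$. In a chart, $\psi_t'-\bar\psi_t=O(E)$ and $\psi_t'-\id=O(\tau)$. Hence
\[
\partial_t(\psi_t'-\bar\psi_t)=\bar Y\circ\psi_t'-\bar Y\circ\bar\psi_t-Z\circ\psi_t'=-Z+O(\tau E),
\]
and so $\psi_1'=\bar\psi_1-Z+O(\tau E)$. On the other hand, the differential of $\bar\psi_1$ is $I+O(\tau)$, and $\sigma^{-1}=\id-Z+O(E^2)$. Therefore
\[
\phi=\bar\psi_1\circ\sigma^{-1}=\bar\psi_1-Z+O(\tau E).
\]
It follows that $\|\psi_1'-\phi\|_0\leq C\tau E$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:exact}}
Let $\tau=\min\{\tau_0,1/(2C_*)\}$ and $Y_0=0$. By Proposition \ref{prop:small}, $E(Y_0)=\|\id-\phi\|_0\leq C\eta^{1/8}$. For large $W$, this is at most $\tau/(2C_*+1)$. By induction, Lemma \ref{lem:step} produces fields $Y_n$ with
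\[
E(Y_n)\leq2^{-n}E(Y_0),\qquad\|Y_{n+1}-Y_n\|_0\leq2^{-n}C_*E(Y_0).
\]
Indeed, these inequalities keep $\|Y_n\|_0+E(Y_n)\leq\tau$ at every stage. By \eqref{eq:korn}, the fields $Y_n$ converge in $C^2$. The limit $Y$ has $E(Y)=0$. Being a Killing field of $\gamma$, it is smooth. \qed

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:main}}
Choose $W_0$ so that Proposition \ref{prop:exact} holds for $W\geq W_0$. The field $Y$ is non-zero, since $\phi\neq\id$. Regard it as a vector field on a small ball in $N^\circ$. By \eqref{eq:conn}, it preserves $\mathrm d\vartheta$. Hence $i_Y\mathrm d\vartheta=-\mathrm df$ for some function $f$ on the ball.

Let $\xi'$ be the sum of $f\xi$ and the horizontal lift of $Y$. Then $\xi'$ preserves $\vartheta$, $\lambda$ and $\gamma$. It is thus a local Killing field of $g$, which commutes with $\xi$ and is independent of it.

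The metric $g$ is real analytic \cite{DK} and $M$ is simply connected. By Nomizu's theorem \cite{Nom}, a germ of $\xi'$ extends to a Killing field on $M$. The extension is complete and commutes with $\xi$. Its flow preserves the discrete set of nuts, and so fixes each of them. The isometries fixing a nut form a closed subgroup of $O(4)$. In this group, the closure of the subgroup generated by $\xi$ and $\xi'$ is a torus of dimension at least two. Since $O(4)$ has rank two, it is a two-torus. It acts effectively and contains the given circle. \qed

\subsection{Proof of Corollary \ref{cor:main}}
The fixed points of the torus are exactly the nuts, and its stabilizers are connected by \cite[Lemma 2.1]{ADN2}. If the number $n$ of nuts is finite, Lemma \ref{lem:curv} gives quadratic curvature decay. Now \cite[Theorem 1]{ADN1} states that a simply connected toric gravitational instanton with $1\leq n<\infty$ fixed points has an ALE, ALF or AF end and is a soliton. This is point \ref{c:soliton}.

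In the remaining points, $M$ has finitely generated homology. Hence $n$ is finite and equals $\chi(M)$; see \cite[III.10 and IV.10]{Bre}.

For $X_3$ we have $n=4$. By the main theorem of \cite{ADN2}, a simply connected toric instanton with four fixed points is one of the following: a collinear multi-Eguchi--Hanson or multi-Taub--NUT metric, one further ALF metric, or an AF instanton of Li and Sun on $X_3$. The last is unique up to scale for each twist. It is the only one whose end has infinite fundamental group, as the end of $X_3$ does. This gives point \ref{c:X3}.

In point \ref{c:old} we have $n\leq3$. The Li--Sun degrees of the two orientations add up to at most $n$ \cite[Remark 2.8]{ADN1}, so one of them is at most $1$. By \cite[Theorem 7.4]{LS}, $g$ is then a Gibbons--Hawking metric, or else Hermitian and non-K\"ahler. The intersection forms of the three manifolds exclude the first alternative. The end is not ALE, since its fundamental group is either infinite or trivial, and an ALE instanton with trivial group is flat. By \cite{BG}, a smooth toric Hermitian non-K\"ahler ALF or AF instanton is Taub--NUT, Kerr, Taub-bolt or Chen--Teo. These are distinguished by their topology.

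Finally, point \ref{c:ALE} is proved for toric ALE instantons in \cite{ADN3}. \qed

\section{Concluding remarks}

An $S^1$-action with a fixed point lifts to the universal cover, with the same weights. If simple connectivity is dropped from Theorem \ref{thm:main}, the conclusion therefore holds on the universal cover.

Large weights enter the proof in two places. They allow branched covers of high degree in Lemma \ref{lem:BG}, and they make $\phi$ a small rotation near $\cC$. An arc of small weight destroys both features, so Conjecture \ref{conj} will require a further idea. What Theorem \ref{thm:main} shows is that a complete, simply connected, non-toric Ricci-flat four-manifold, with a circle action that has fixed points, must contain a bolt or a nut with a weight less than $W_0$.

\end{document}
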